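\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\def\R{{\mathbb R}}
\def\Z{{\mathbb Z}}
\def\HH{{\mathbb H}}
\def\cS{{\mathcal S}}
\def\cP{{\mathcal P}}
\def\cU{{\mathcal U}}
\def\cZ{{\mathcal Z}}
\def\cN{{\mathcal N}}
\def\la{\langle}
\def\ra{\rangle}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Ind}{Ind}

\title{Limit groups are Kleinian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We show that every limit group is a geometrically finite group of
isometries of some real hyperbolic space, and that its cusps can be
prescribed. In particular, hyperbolic limit groups are convex cocompact.
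\end{abstract}
\maketitle

\section{Introduction}

A \emph{Kleinian group} is a discrete group of isometries of real
hyperbolic space $\HH^n$, where $n$ is arbitrary. A torsion-free
Kleinian group is \emph{geometrically finite} if the unit neighborhood
of its convex core has finite volume, and \emph{convex cocompact} if
the core is compact; see \cite{bowditch}. Geometrically finite groups
are the standard examples of CAT(0) groups with isolated flats
\cite{hk}: they act on the convex hull of the limit set with horoballs
removed. In this paper we show that all limit groups are among these
examples.

A \emph{limit group} is a finitely generated group each finite subset
of which is mapped injectively by some homomorphism to a free group
\cite{km,sela}. Alibegovi\'c and Bestvina \cite{ab} proved that limit
groups act geometrically on CAT(0) spaces with isolated flats. Brown
\cite{brown} showed that the hyperbolic ones act geometrically on
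CAT($-1$) 2-complexes. Limit groups are also virtually compact special
\cite{wise}, so the hyperbolic ones have Anosov representations in
higher rank \cite{dfwz}. The existing constructions in $\HH^n$ require
more. The combination theorem of Baker and Cooper \cite{bc} needs large
collars, which are usually obtained by passing to subgroups of finite
index. The theorems of Kapovich \cite{polygons} and of Desgroseilliers
and Haglund \cite{dh} concern particular polygonal complexes.

The next proposition collects what we use about limit groups. For
(1)--(3) see \cite{km,cg}. Part (4) is due to Dahmani \cite{dahmani} and
Alibegovi\'c \cite{alibegovic}, with the cyclic subgroups added by
\cite{osin}. Part (5) is Wilton's theorem \cite{wilton}, (6) is due to
Minasyan and Mineh \cite{mm}, and (7) is a case of
Mart\'{\i}nez-Pedroza's theorem \cite[Theorem 1.1]{mp}. Maximal abelian
subgroups are understood to be nontrivial.

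\begin{prop}\label{basic}
Let $G$ be a limit group.
\begin{enumerate}
\item $G$ is torsion-free. Its maximal abelian subgroups are finitely
generated and malnormal, distinct ones intersect trivially, and the
noncyclic ones form finitely many conjugacy classes.
\item Finitely generated subgroups and free products of limit groups are
limit groups.
\item $G$ embeds in a limit group obtained from the trivial group by
finitely many steps $\Gamma\mapsto\la\Gamma,t\mid[t,C]=1\ra$, with $C$
trivial or maximal abelian in $\Gamma$.
\item $G$ is hyperbolic relative to any finite set of conjugacy classes
of maximal abelian subgroups that includes the noncyclic ones.
\item Each finitely generated subgroup is a retract of a subgroup of
finite index.
\item If $J,J'<G$ are finitely generated then each double coset $JgJ'$
is closed in the profinite topology.
\item In the situation of (4), let $J$ be relatively quasiconvex and $P$
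a peripheral subgroup with $J\cap P=1$. If $Q<P$ avoids a certain finite
set of nontrivial elements, then $\la J,Q\ra=J*Q$ is relatively
quasiconvex, and each of its parabolic subgroups is conjugate in $J*Q$
into $J$ or $Q$.
\end{enumerate}
\end{prop}

\begin{thm*}
Let $L$ be a limit group, and choose finitely many conjugacy classes of
maximal abelian subgroups, including all the noncyclic ones. For some $n$
there is a discrete, faithful, geometrically finite representation
$L\to SO_0(n,1)$ whose maximal parabolic subgroups are exactly the chosen
ones. In particular, every hyperbolic limit group is convex cocompact.
\end{thm*}

A discrete copy of $\Z^2$ is always parabolic, so the hypothesis on the
chosen classes is necessary. The Theorem implies the main theorem of
\cite{ab}. It also implies that hyperbolic limit groups are CAT($-1$),
though without Brown's bound on the dimension. For a free group it says
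that any finite set of nontrivial words can be made parabolic. The
dimension $n$ cannot be bounded, even for groups of cohomological
dimension 2 (Proposition \ref{dimension}).

The proof is an induction along a sequence of HNN extensions
$G=A*_C$. The inductive statement is in Section \ref{framed}. The main
difficulty is that an element which has to become parabolic may be
hyperbolic in the Bass--Serre tree, and its axis may overlap its
translates in long segments. After some group theory in Section
\ref{tree}, we enlarge a representation of $A$ in Section \ref{block} so
that each such axis carries a small invariant subspace. In Section
\ref{gluing} we glue copies of the enlarged space orthogonally along the
tree. This gives the geometry we want, but in infinite dimension. In
Section \ref{finite} we close the construction up in finite dimension.
Two algebraic propositions are proved in the Appendix.

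Placing hyperbolic subspaces orthogonally in a larger space is an idea
from \cite{bc,polygons,dh}, and trees were embedded in
infinite-dimensional hyperbolic space in \cite{bim}. Xu \cite{xu} proved
stability of convex cocompactness in infinite dimension. Extending a
partial isometry to get a finite-dimensional approximation goes back to
Choi \cite{choi}. Such approximations for unitary representations of
limit groups are studied in \cite{ffw}.

\section{Framed representations}\label{framed}

A \emph{Lorentz space} $V$ is the orthogonal sum of a negative definite
line and a positive definite space, with a chosen sheet $\HH(V)$ of the
hyperboloid $\la x,x\ra=-1$. Isometries preserve the sheet. We allow
$\dim V=\infty$. Any finite subset of $\HH(V)$ lies in a copy of some
$\HH^n$, so the constants of hyperbolic geometry do not depend on $V$. A
nonzero vector $w$ is \emph{causal} if $\la w,w\ra\le0$. We put
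$|w|=\la w,w\ra^{1/2}$ when $\la w,w\ra\geq0$, and write $\ominus$ for
orthogonal complements. If $U\subset V$ is a finite-dimensional Lorentz
subspace, then $\pr_U$ is the orthogonal projection and
$\pi_U:\HH(V)\to\HH(U)$ is the nearest point projection. Thus
$\pr_Ux=\cosh d(x,\HH(U))\,\pi_Ux$.

\begin{lemma}\label{two}
Let $U,U'$ be finite-dimensional Lorentz subspaces and $I=U\cap U'$.
\begin{enumerate}
\item If $I$ has no causal vector, then $d(\HH(U),\HH(U'))>0$, the set
$\pi_{U'}\HH(U)$ is bounded, and the pairs in $\HH(U)\times\HH(U')$ at
distance $\le R$ form a compact set for each $R$.
\item If $I$ is Lorentz, there is $K$ such that all $x\in\HH(U)$ satisfy
$d(\pi_{U'}x,\HH(I))\le K$ and $d(x,\HH(I))\le Kd(x,\HH(U'))$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (1) the two subspaces have disjoint closures in the compactification
of $\HH(U+U')$, and the claims follow. In (2) write $x=i+w$ with $i\in I$
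and $w\perp I$, so that $|w|^2<-\la i,i\ra$. There is $\vartheta>0$,
independent of $x$, with $|\pr_{U'}w|\le|w|\cos\vartheta$. Hence
$\tanh d(\pi_{U'}x,\HH(I))\le\cos\vartheta$ and
$\sinh d(x,\HH(U'))\ge\sin\vartheta\,\sinh d(x,\HH(I))$.
\end{proof}

\begin{definition}
A \emph{family of strands} for a limit group $G$ is a nonempty $G$-set
$\cS$ with finitely many orbits, such that each stabilizer $G_s$ is
trivial or maximal abelian, each maximal abelian subgroup fixes at most
one strand, and each noncyclic one fixes a strand.

A \emph{frame} consists of spaces $E_s=\R^{d_s,1}$ and an action of $G$
on their disjoint union by maps $\theta(g,s):E_s\to E_{gs}$ in
$SO_0(d_s,1)$. We require that $G_s$ act properly on $\HH(E_s)$, and
that $d_s=0$ if $G_s=1$. A sequence of frames $\theta_k$ on the same
spaces is \emph{flattening} if $\theta_k(g,s)\to\mathrm{Id}$ for all $g$
and $s$.
\end{definition}

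We write $o_s$ for the standard base point of $\HH(E_s)$, $x^0$ for the
time coordinate, and $\|x\|$ for the Euclidean coordinate norm.

\begin{example}\label{frames}
Let $P\cong\Z^r$ act on $\HH^{r+1}$ as the parabolic translation lattice
$\frac1k\Z^r$. If $r=1$, we may instead let it act on $\HH^1$ with
translation length $\frac1k$. A choice of coset representatives turns
either action into a flattening sequence on the orbit $G/P$.
\end{example}

A \emph{framed representation} is an isometric action of $G$ on a
Lorentz space $V$ with an equivariant family of isometric embeddings
$\iota_s:E_s\to V$. We put $V_s=\iota_sE_s$, $\HH_s=\HH(V_s)$ and
$\pr_s=\pr_{V_s}$, and often identify $E_s$ with $V_s$.

\begin{definition}
A framed representation is \emph{good} if
\begin{enumerate}
\item $V_s\cap V_{s'}$ has no causal vector when $s\ne s'$,
\item for each $R$ there are finitely many orbits of pairs $(s,s')$ with
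$d(\HH_s,\HH_{s'})\le R$, and
\item $Y=\bigcup_s\HH_s$ is quasiconvex.
\end{enumerate}
\end{definition}

Form a connected space $X$ from $\bigsqcup_s\HH(E_s)$ by attaching
finitely many orbits of unit edges, called \emph{bridges}. It is a proper
geodesic space on which $G$ acts properly. The $\iota_s$ extend to an
equivariant Lipschitz map $f:X\to\HH(V)$ that sends bridges to geodesic
segments.

\begin{lemma}\label{qi}
If the $\HH_s$ are pairwise disjoint, the following are equivalent.
\begin{enumerate}
\item[(a)] $V$ is good.
\item[(b)] $Y$ is quasiconvex, and for $x,y\in\bigsqcup\HH(E_s)$ the
distance $d_X(x,y)$ is bounded in terms of $d(fx,fy)$.
\item[(c)] $f$ is a quasi-isometric embedding.
\end{enumerate}
\end{lemma}

\begin{proof}
Lemma \ref{two}(1) shows that (a) implies (b). To get (c) from (b),
approximate a geodesic $[fx,fy]$ by a chain of points of $Y$. Assume (c).
Then $Y$ is quasiconvex by the Morse lemma. A path between different
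strands crosses a bridge, so the pairs $(x,y)$ in different strands with
$d(fx,fy)\le R$ lie in the $G$-orbit of a compact subset of $X\times X$.
This gives (2). Since $G_s\cap G_{s'}=1$, those pairs that lie in two
given strands form a bounded set. So $\HH_s$ and $\HH_{s'}$ share no
point at infinity, which gives (1).
\end{proof}

In particular, in a good representation $G$ acts metrically properly,
and each bounded set meets finitely many $\HH_s$.

\begin{lemma}\label{stable}
Let $V$ be good. There is a finite set of pairs $(s,s')$ with the
following property. A representation $V'$ with the same frame is good if
$\la\iota'_sx,\iota'_{s'}y\ra=\la\iota_sx,\iota_{s'}y\ra$ for these
pairs and all $x\in E_s$, $y\in E_{s'}$.
\end{lemma}

\begin{proof}
Fix $R$. Two points of $X$ at distance $\le R$ are joined by a geodesic
inside one strand, or else lie in a translate of a fixed compact set. So
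finitely many of the stated equalities force $d(f'x,f'y)=d(fx,fy)$
whenever $d_X(x,y)\le R$. For large $R$, the local-to-global principle
for quasigeodesics \cite[Chapter 3]{cdp} makes $f'$ a quasi-isometric
embedding, with constants independent of $R$ and $V'$. Increasing $R$, we
see that $f'x=f'y$ implies $d_X(x,y)\le R$ and hence $fx=fy$. Now apply
Lemma \ref{qi}.
\end{proof}

The induction has to carry two further properties.

\begin{definition}
A pair of distinct strands $(s,s')$ is
\emph{$(\epsilon,\delta)$-flexible} if, whenever $u\in E_s$ and
$u'\in E_{s'}$ satisfy $\|u-o_s\|\le\delta$ and
$\|u'-o_{s'}\|\le\delta$, there is $b\in V$ with
$$\pr_sb=u,\qquad\pr_{s'}b=u',\qquad\la b,b\ra<-1+\epsilon.$$
A finite-dimensional framed representation is \emph{even} if it has
determinant 1 and, for each $s$, every nontrivial character
$G_s\to\{\pm1\}$ has even multiplicity in $V\ominus V_s$.
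\end{definition}

Flexibility implies $V_s\cap V_{s'}=0$. We may take $b\in V_s+V_{s'}$, so
flexibility depends only on the inner products between $V_s$ and
$V_{s'}$.

Call a group \emph{layered} if it is obtained from the trivial group by
finitely many HNN extensions
\begin{equation}\label{hnn}
G=\la A,t\mid tct^{-1}=\varphi(c),\ c\in C\ra,\qquad\varphi:C\to C',
\end{equation}
where $C$ and $C'$ are both trivial or both maximal abelian in $A$. Every
limit group is a free factor of a layered limit group (Proposition
\ref{layered}).

\begin{thm}\label{induction}
Let $G$ be a layered limit group with a family of strands and a
flattening sequence of frames $\theta_k$. For each finite set $\cP$ of
pairs of distinct strands and each $\epsilon>0$ there is $\delta>0$ with
the following property. For all large $k$ there is a finite-dimensional,
good, even representation with frame $\theta_k$ in which the pairs in
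$\cP$ are $(\epsilon,\delta)$-flexible.
\end{thm}

If $G=1$, send the $o_s$ to distinct, nearby points of a hyperbolic
space. For two of them at distance $d$, the vector
$b=(o_s+o_{s'})/(1+\cosh d)$ has projections $o_s,o_{s'}$ and
$\la b,b\ra=-2/(1+\cosh d)$. Flexibility follows by continuity. Sections
\ref{tree}--\ref{finite} give the inductive step.

\section{Seams and threads}\label{tree}

Let $G$ be a limit group of the form \eqref{hnn}, with Bass--Serre tree
$T$. Let $v$ be the vertex fixed by $A$. Let $e^-$ and $e^+=te^-$ be the
edges joining $v$ to $t^{-1}v$ and $tv$. Their stabilizers are $C$ and
$C'$.

Suppose $C\ne1$. If $C$ and $C'$ are not conjugate in $A$, then by
malnormality each nontrivial $c\in C$ fixes exactly the edge $e^-$, and
its centralizer is $C$. If they are conjugate, we change $t$ so that
$C=C'$. Then $t$ centralizes $C$ by Proposition \ref{basic}(1), the fixed
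set of $c$ is the axis of $t$, and its centralizer is $C\times\la t\ra$.

We may assume that this centralizer fixes a strand. If it does not, it
is cyclic, and we add an orbit of strands with the $\HH^1$ frames of
Example \ref{frames}. When $C=1$ we add a free orbit of strands, one for
each edge of $T$. The added $\HH_s$ stay at bounded distance from a
$G$-orbit, so goodness survives when they are forgotten again. Each edge
$e$ now determines a strand $z(e)$.

We assign equivariantly to each strand $s$ a subtree $T_s$, its
\emph{support}.
\begin{itemize}
\item The strands $z=z(e)$ are \emph{seams}. The support of $z$ is the
union of the edges $e$ with $z(e)=z$, which is an edge or a line. These
edges have a common stabilizer $C_z$, and $G_z$ centralizes it.
\item A strand $\lambda$ whose stabilizer is nontrivial and acts freely
on $T$ is a \emph{thread}. Its stabilizer is cyclic and its support is
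the axis.
\item The stabilizer of any other strand fixes a vertex, which we take as
the support.
\end{itemize}
For a vertex or an edge path $\omega$, let $\cS_\omega$ be the set of
strands whose support contains $\omega$. Write
$\cS_v=\cS^0\sqcup\Lambda$, where $\Lambda$ consists of the threads. Then
$\cS^0$ is a family of strands for $A$, and the frames restrict to it.
The group $A$ acts freely on $\Lambda$ with finitely many orbits.

Let $\cZ\subset\cS^0$ be the set of seams through $v$. A thread through a
vertex contains two edges there. We call their seams, which may be equal,
its \emph{ends} at that vertex. For $z\in\cZ$, let $\Lambda_z$ be the set
of threads that have $z$ as an end at $v$. It has finitely many orbits
under $A_z=C_z$. If $z\ne z'$, each $C_z$-orbit meets
$\Lambda_z\cap\Lambda_{z'}$ at most once, since $C_z\cap C_{z'}=1$. So
this intersection is finite.

\begin{lemma}\label{overlap}
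There is $\ell\ge1$ such that the supports of distinct strands share at
most $\ell$ edges.
\end{lemma}

\begin{proof}
Distinct seams share no edge. If a thread $\lambda$ overlapped a seam $z$
for longer than its period, then $G_\lambda$ would fix $z$, which is
impossible. Hence a long overlap of two threads $\lambda,\mu$ contains
many vertices at which the seam changes. Two of these vertices differ
both by a nontrivial $g\in G_\lambda$ and by some $h\in G_\mu$. Then
$h^{-1}g$ fixes two edges in distinct seams, so $g=h$ and $\lambda=\mu$.
\end{proof}

A pair of threads $(\lambda,\mu)$ is \emph{special} if $\lambda=\mu$, or
if at some vertex $\lambda$ and $\mu$ have the same two distinct ends.
There are finitely many $G$-orbits of special pairs. By Lemma
\ref{overlap} there are finitely many $A$-orbits of special pairs in
$\Lambda\times\Lambda$, and the two threads in such a pair have a common
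end at $v$.

We need two lemmas on subgroups of finite index. Call a subgroup
\emph{basic} if it is a relatively quasiconvex free product
$J=Q_1*\dots*Q_m$, where $Q_i\ne1$ has finite index in $G_{s_i}$, and if
every strand $s$ with $G_s\cap J\ne1$ lies in some $Js_i$. A nontrivial
stabilizer $G_s$ is basic.

\begin{lemma}\label{free}
Let $J$ be basic. Let $s'_1,\dots,s'_r$ be strands with nontrivial
stabilizers, in distinct $J$-orbits other than the $Js_i$. Then there are
finite index subgroups $Q'_j<G_{s'_j}$, inside any given finite index
subgroup of $G$, which generate with $J$ a basic subgroup
$J*Q'_1*\dots*Q'_r$.
\end{lemma}

\begin{proof}
By Proposition \ref{basic}(6) there is a finite index subgroup $H>J$
under which each $s'_j$ is inequivalent to the $s_i$ and to the other
$s'_{j'}$. Add factors $Q'_j<H$ one at a time, using Proposition
\ref{basic}(7). By the choice of $H$, the group constructed so far always
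meets the next stabilizer trivially.
\end{proof}

We say that a statement holds for \emph{deep} $N$ if it holds for all
finite index normal subgroups $N$ of $G$ contained in some fixed one. We
write $A^0=A\cap N$ and $C_z^0=C_z\cap N$.

\begin{lemma}\label{module}
Let $\cN$ be a symmetric $A$-invariant set of pairs of distinct elements
of $\cZ$, with finitely many orbits. For deep $N$ the following holds.
Every equivariant family $(\tau_z)_{z\in\cZ}$ of finite-dimensional
Euclidean spaces embeds equivariantly and isometrically in a
finite-dimensional orthogonal $A$-module, so that for
$(z,z'),(z,z'')\in\cN$
\begin{enumerate}
\item $\tau_z\perp\tau_{z'}$,
\item $C_z^0$ fixes $\tau_{z'}$ pointwise, and
\item $\tau_{z'}\perp\tau_{z''}$ unless $z''\in C_z^0z'$.
\end{enumerate}
\end{lemma}

\begin{proof}
We treat one orbit $Az_0\subset\cZ$ and then take the orthogonal sum over
the orbits. If $C=1$, induce the trivial action on $\tau_{z_0}$ from a
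finite index subgroup of $A$ that avoids a suitable finite set.

Otherwise let $D=C_{z_0}$, and let $z_1,\dots,z_m$ represent the
$D$-orbits of seams $z$ with $(z,z_0)\in\cN$. Put $D_i=C^0_{z_i}$. By
Lemma \ref{free} for $A$ and Proposition \ref{basic}(6), for deep $N$
these groups generate $J=D*D_1*\dots*D_m$. Let $r:H\to J$ be a retraction
from a finite index subgroup of $A$. The seams $z_0,\dots,z_m$ lie in
distinct $H$-orbits, since otherwise, applying $r$, one free factor would
be conjugate in $J$ into another. Also $H\cap C_{z_i}=D_i$. Indeed, if
$h\in H\cap C_{z_i}$ then $r(h)$ centralizes $D_i$, so it lies in $D_i$.
It agrees with $h$ after taking a power, so it equals $h$.

Let $H$ act on $\tau_{z_0}$ through $r$ and the projection $J\to D$, and
induce to $A$. Then $\tau_{az_0}=a\tau_{z_0}$ is orthogonal to
$\tau_{z_0}$ unless $a\in H$. This gives (1), and (2) holds because $D_i$
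acts trivially. For (3), let $z'=z_0$ and $z''=hz_0$ with $h\in H$. Write
$z=dz_i$ and $h^{-1}z=d'z_j$ with $d,d'\in D$. Then $i=j$ and
$d^{-1}hd'\in D_i$, so $z''\in dD_id^{-1}z_0=C_z^0z_0$.
\end{proof}

\section{Building a block}\label{block}

Assume Theorem \ref{induction} for $A$, and fix $\theta_k$, $\cP$ and
$\epsilon$ for $G$. We will enlarge a representation of $A$ so that it
contains a copy of $E_\lambda$ for every $\lambda\in\Lambda$, and so that
the strands through $e^-$ and through $e^+$ span isometric subspaces.

Constants in $O(\cdot)$ depend only on the splitting, the strands, the
$d_s$ and $\cP$. Let $\eta>0$ be small in terms of these data and
$\epsilon$, and put $\kappa=\sqrt{1+2\eta^2}$. Let $\cP^0$ be a finite
set of pairs in $\cS^0$ that represents each $A$-orbit of pairs of
distinct ends of a thread. We also include in $\cP^0$ the pairs named in
the proof of Lemma \ref{flex}, which depend only on $\cP$. Theorem
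\ref{induction} for $A$, $\cP^0$ and $\eta^3$ gives a constant
$\delta_0\le1$ and, for large $k$, a representation $V$ of $A$.

Several objects below are defined in coordinates on orbit representatives
and then extended equivariantly. We compare such definitions only on
finitely many orbits, where they differ by $o(1)$ as $k\to\infty$. We
take $k$ so large that these errors are absorbed in $O(\eta^3)$.

For $\sigma\subset\cS_v$, let $M(\sigma)$ be the direct sum of the
$E_\lambda$ over the threads $\lambda\in\sigma$. Put $M=M(\Lambda)$ and
$M_z=M(\Lambda_z)$. On $M$ we use the $A$-invariant versions of $\|x\|$
and $x^0$. Let $\Delta$ be the form on $M$ that makes the $E_\lambda$
orthogonal and equals $\la x,y\ra+\kappa^2x^0y^0$ on each of them. Then
$\Delta(x,x)\ge2\eta^2\|x\|^2$.

{\bf Step 1. The components in $V$.}
The group $G$ acts freely on the pairs $(z,\lambda)$ consisting of a seam
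and a thread that share an edge. For these pairs define
$p_z:E_\lambda\to E_z$ equivariantly, by $p_z(x)=\kappa x^0o_z$ on orbit
representatives. For special pairs define a symmetric $G$-invariant
pairing $B$ on $E_\lambda\times E_\mu$. It is the Lorentz form if
$\lambda=\mu$, and it is $-\kappa^2x^0y^0$ on orbit representatives of
the remaining unordered pairs. (No element swaps two threads, since its
square would fix both.)

There is an $A$-equivariant linear map $\alpha:M\to V$ with
$\pr_z\alpha=p_z$ on each $M_z$, such that
$\alpha_z=\alpha-\pr_z\alpha$ satisfies
\begin{equation}\label{small}
|\alpha_z(x)|^2=O(\eta^3)\|x\|^2\qquad(x\in E_\lambda,\ \lambda\in\Lambda_z).
\end{equation}
It suffices to define $\alpha$ on orbit representatives. If both ends of
$\lambda$ are $z$, take $\alpha=p_z$. If the ends are $z\ne z'$,
flexibility gives $b$ with projections $o_z,o_{z'}$, and $b-o_z$,
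$b-o_{z'}$ have squared norm $O(\eta^3)$. The map $x\mapsto\kappa x^0b$
has the required projections up to $o(1)$. Differences of vectors
provided by flexibility correct this error, and their components
orthogonal to $V_z$ and to $V_{z'}$ have size $o(1)/\delta_0$.

{\bf Step 2. Choosing $N$.}
Let $\cU$ consist of the singletons in $\cS_v$ and the nonempty sets
$\cS_\omega$, where $\omega$ is a path of positive length starting at
$v$. By Lemma \ref{overlap} it has finitely many $A$-orbits. Its members
are of two kinds, and we give each an \emph{anchor} in $\HH(V)$.
\begin{itemize}
\item[(I)] $\sigma$ is a finite set of threads. It lies in $\Lambda_z$
for a seam $z=z_\sigma$, chosen equivariantly. Its anchor is the compact
set of points of $\HH(V)$ proportional to a vector $\alpha(x)$ with
$x\in M(\sigma)$, $\|x\|=1$ and $\la\alpha x,\alpha x\ra\le-\eta^2$.
\item[(II)] $\sigma$ contains exactly one $s\in\cS^0$. Either
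$\sigma=\{s\}$, or $s$ is a seam $z=z_\sigma$ and the rest of $\sigma$ is
a $C_z$-invariant subset of $\Lambda_z$. Its anchor is the closed
1-neighborhood of $\HH_s$.
\end{itemize}
Each $s\in\cS^0$ lies in finitely many members of $\cU$. Since $V$ is
good, for each $R$ there are finitely many orbits of pairs in $\cU$ whose
anchors come within $R$. Call $\sigma,\sigma'$ \emph{near} if they are
equal or their anchors meet. Let $\cN$ consist of the pairs of distinct
ends of threads and the pairs $(z_\sigma,z(e))$, in either order, with
$\sigma$ near $\cS_e$ and $z_\sigma\ne z(e)$.

Choose $N$ so deep that Lemma \ref{module} applies and the following
hold.
\begin{enumerate}
\item[(D1)] If $\lambda,\mu\in\Lambda_z$, $c\in C_z^0$, and both
$(\lambda,\mu)$ and $(\lambda,c\mu)$ are special, then $c=1$.
\item[(D2)] If $\lambda,\mu\in\Lambda_z$, $h\in A^0$ and $(\lambda,h\mu)$
is special, then $h\in C_z^0$.
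\item[(D3)] If $\sigma,\sigma'$ are near and of kind (I), then distinct
threads of $\sigma\cup\sigma'$ lie in distinct $A^0$-orbits.
\item[(D4)] If $\sigma$ is of kind (I), $z=z_\sigma$ and $(z,z')\in\cN$,
then no nontrivial element of $C_z^0$ moves a thread of $\sigma$ into
$\Lambda_{z'}$.
\end{enumerate}
Conditions (D1), (D3) and (D4) exclude finitely many conjugacy classes of
nontrivial elements. For (D2), write $\lambda=c_1\lambda_0$ and
$\mu=c_2\mu_0$, where $c_i\in C_z$ and $\lambda_0,\mu_0$ come from a
finite set. Then $c_1^{-1}hc_2$ lies in a finite set, and the elements of
that set outside $C_z$ are outside $C_zN$ for deep $N$. Finitely many
similar conditions are added in the proof of Lemma \ref{flex}.

{\bf Step 3. Dominating $\alpha_z$.}
For a seam $z$ and a thread $\lambda$ sharing an edge, let $(\,,)_z$ be a
Euclidean inner product on $E_\lambda$. We take it $G$-equivariant in
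$(z,\lambda)$ and standard on orbit representatives. For $z=z(e^-)$ and
$z=z(e^+)$, choose orthonormal bases in one $E_\lambda$ from each
$C_z$-orbit in $\Lambda_z$. Let $y_1,\dots,y_m$ be the images of all
these basis vectors under the respective maps $\alpha_z$. Define
$$\psi(c)=\eta^3\,\mathbf 1_{C\cap N}(c)+4m\sum_{j=1}^m\la y_j,cy_j\ra
\qquad(c\in C),$$
where $c$ acts through $\varphi$ on the vectors that come from $z(e^+)$.
This is a diagonal matrix coefficient of a finite-dimensional orthogonal
$C$-module, and $\psi=O(\eta^3)$. Conjugation transports it to a function
$\psi_z$ on each $C_z$.

For $z\in\cZ$ define a form $\Psi_z$ on $M_z$. Threads in different
$C_z$-orbits are orthogonal, and $\Psi_z(x,cy)=\psi_z(c)(x,y)_z$ for
$x,y\in E_\lambda$ and $c\in C_z$. This form is positive semidefinite and
has finite rank. Write $x\in M_z$ as a combination of the chosen basis
vectors with coefficients $\xi_j\in\R[C_z]$. Then
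$$|\alpha_z(x)|^2=\Big|\sum\xi_jy_j\Big|^2\le m\sum|\xi_jy_j|^2
\le\tfrac14\Psi_z(x,x).$$
So $\beta_z(x,y)=\Psi_z(x,y)-\la\alpha_zx,\alpha_zy\ra$ is a form of
finite rank with $\frac34\Psi_z\le\beta_z\le\Psi_z$. Let $\tau_z$ be the
Euclidean space $M_z/\ker\beta_z$, and write $[x]_z$ for the class of
$x$. Embed the $\tau_z$ in a module $U_1$ by Lemma \ref{module}. Define
$\nu_1:M\to U_1$ on $E_\lambda$ as the sum of $[x]_z$ over the one or two
ends $z$ of $\lambda$.

{\bf Step 4. Correcting the special pairs.}
For $x\in E_\lambda$ and $y\in E_\mu$ with $\lambda,\mu\in\Lambda$, put
$$\gamma(x,y)=B(x,y)-\la\alpha x,\alpha y\ra-\la\nu_1x,\nu_1y\ra$$
if $(\lambda,\mu)$ is special, and $\gamma(x,y)=0$ otherwise. By
\eqref{small}, $\la\alpha x,\alpha y\ra=-\kappa^2x^0y^0+
O(\eta^3)\|x\|\|y\|$ on special pairs. So the matrix of $\gamma-\Delta$
has entries $O(\eta^3)$, with boundedly many nonzero entries in each row.
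Let $U_0$ be the finite-dimensional space of $A^0$-coinvariants of $M$,
with the $A$-invariant form
$$\la\bar x,\bar y\ra=\sum_{h\in A^0}\gamma(x,hy).$$
The form $\Delta$ and the norm $\|\cdot\|$ descend to $U_0$, one summand
for each $A^0$-orbit of threads. For small $\eta$,
\begin{equation}\label{positive}
\eta^2\|\bar x\|^2\le\tfrac12\Delta(\bar x,\bar x)\le|\bar x|^2\le
2\Delta(\bar x,\bar x).
\end{equation}

The \emph{block} is the Lorentz $A$-module $W=V\oplus U$, where
$U=U_1\oplus U_0$. Define $\nu(x)=\nu_1(x)+\bar x$ and
$\iota=\alpha+\nu:M\to W$. Put $V_\lambda=\iota(E_\lambda)$ and
$V_\sigma=\sum_{s\in\sigma}V_s$. For an edge $e$ at $v$ put
$V_e=V_{\cS_e}$. We use the corresponding notation $\HH_\sigma$, $\HH_e$,
$\pr_e$, $\pi_e$.

\begin{lemma}\label{match}
The map $\iota$ is isometric on each $E_\lambda$. The maps
$\theta(t,s)$, for $s\in\cS_{e^-}$, combine to an isometry
$t_0:V_{e^-}\to V_{e^+}$ with $t_0c=\varphi(c)t_0$ for $c\in C$.
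\end{lemma}

\begin{proof}
Let $x\in E_\lambda$ and $y\in E_\mu$ with $\lambda,\mu\in\Lambda_z$.
Write $\nu_1(x)=[x]_z+x'$, where $x'$ comes from the other end of
$\lambda$ or is zero, and define $y'$ likewise. By Lemma
\ref{module}(1),
$$\la\iota x,\iota y\ra=\la p_zx,p_zy\ra+\Psi_z(x,y)+
\big(\la x',y'\ra+\la\bar x,\bar y\ra\big).$$
By Lemma \ref{module}(2), the term in parentheses does not change when
$y$ is replaced by $cy$ with $c\in C^0_z$. By Lemma \ref{module}(3) and
(D2), it vanishes unless $(\lambda,c\mu)$ is special for some
$c\in C_z^0$. On a special pair, (D1) and (D2) give
$\la\bar x,\bar y\ra=\gamma(x,y)$, so $\la\iota x,\iota y\ra=B(x,y)$.
This proves the first claim.

These three facts determine $\la\iota x,\iota y\ra$ in terms of $p_z$,
$\Psi_z$, $B$ and $N$, all of which are $G$-equivariant. Also
$\la\iota x,u\ra=\la p_zx,u\ra$ for $u\in V_z$. Hence $t$ preserves the
forms pulled back to $\bigoplus_{s\in\cS_e}E_s$ for $e=e^\mp$. The space
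$V_e$ is nondegenerate, so it is the quotient of this sum by the radical.
\end{proof}

We record two consequences of Step 3. For $x\in M_z$ we have
$|\nu(x)|^2\ge\beta_z(x,x)\ge3|\alpha_z(x)|^2$. Therefore
\begin{equation}\label{steep}
|\pr_Vw|\le\tfrac12|w|\qquad\text{for }w\in(V_z+\iota M_z)\ominus V_z.
\end{equation}
Next, if $[x]_z=0$ then the first term of $\psi$ forces $x$ to vanish in
the $C_z^0$-coinvariants of $M_z$. The other components of $\nu(x)$
factor through these coinvariants. So for $x\in M_z$,
\begin{equation}\label{kernel}
\nu(x)=0\iff[x]_z=0\iff\Psi_z(x,x)=0.
\end{equation}
In that case $\iota(x)\in V_z$. Moreover, the kernel described in
\eqref{kernel} is a direct sum over the $C_z$-orbits in $\Lambda_z$.

\begin{lemma}\label{geometry}
Let $e$ be an edge at $v$.
\begin{enumerate}
\item For each $R$ there are finitely many $A$-orbits of pairs in $\cU$
with $d(\HH_\sigma,\HH_{\sigma'})\le R$.
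\item $\pi_e\HH(V)$ lies within distance 1 of $\HH_{z(e)}$.
\item For $s\ne s'$ in $\cS_v$, the space $V_s\cap V_{s'}$ has no causal
vector.
\item Let $\sigma\in\cU$. If $\sigma\cap\cS_e\ne\emptyset$ then
$V_\sigma\cap V_e=V_{\sigma\cap\cS_e}$. Otherwise $V_\sigma\cap V_e$ has
no causal vector.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $w\in V_\sigma$ be causal. For kind (I), $w=\iota(x)$ and
$\la\alpha x,\alpha x\ra\le-|\bar x|^2\le-\eta^2\|x\|^2$ by (D3) and
\eqref{positive}. So $\pr_Vw$ represents a point of the anchor. For kind
(II), \eqref{steep} gives the same conclusion unless $w$ is a null vector
of $V_s$. As $\pi_V$ is 1-Lipschitz, (1) follows. Since $V$ is good, it
also follows that $V_\sigma\cap V_{\sigma'}$ has no causal vector unless
$\sigma$ and $\sigma'$ are near.

For (2), write a point of $\HH(V)$ as $u+y$ with $u\in V_{z(e)}$ and
$y\perp V_{z(e)}$. Its projection to $V_e$ is $u+w$, where
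$|w|^2=\la y,w\ra\le\frac12|y||w|$ by \eqref{steep}. Since
$|y|^2<-\la u,u\ra$ and $\tanh1>\frac12$, the claim follows.

Part (3) is known when $s,s'\in\cS^0$. If exactly one of them is a
thread, use that $\nu$ is injective on $E_\lambda$. For two near threads
use (D3).

In (4) we may assume that $\sigma$ and $\cS_e$ are near. Put $z'=z(e)$,
and let
$$w=u+\iota(x)=u'+\iota(x'),\qquad x\in M(\sigma),\quad
x'\in M(\cS_e),\quad u'\in V_{z'}.$$
Here $u=0$ for kind (I) and $u\in V_s$ for kind (II). Then
$\nu(x)=\nu(x')$.

{\bf Claim.} There is $x''\in M(\sigma\cap\cS_e)$ with
$\nu(x'')=\nu(x)$.

This is clear if $\sigma$ has no threads. Otherwise let $z=z_\sigma$. We
first find such an $x''$ in $M(\sigma\cap\Lambda_{z'})$. If $z=z'$, take
$x''=x$. If $z\ne z'$, project $\nu(x)$ to $\tau_{z'}$. By Lemma
\ref{module}, the component $x_\lambda\in E_\lambda$ of $x$ contributes
only if $c\lambda\in\Lambda_{z'}$ for some $c\in C_z^0$, and it then
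contributes $[cx_\lambda]_{z'}$. We have $c\lambda\in\sigma$, by (D4) for
kind (I) and by invariance for kind (II). Let $x''$ be the sum of these
vectors $cx_\lambda$. The projection of $\nu(x')$ to $\tau_{z'}$ is
$[x']_{z'}$, so $[x''-x']_{z'}=0$, and $\nu(x'')=\nu(x')$ by
\eqref{kernel}. In both cases, $\cS_e$ is $C_{z'}$-invariant and the
kernel in \eqref{kernel} splits over the $C_{z'}$-orbits. So the part of
$x''$ outside $M(\cS_e)$ can be discarded. This proves the Claim.

For kind (I), $\nu$ is injective on $M(\sigma)$, so $w=\iota(x'')$ and we
are done. For kind (II), $w-\iota(x'')\in V_s\cap V_{z'}$. If $s=z'$ we
are done. If $s\ne z'$ and $\sigma\cap\cS_e\ne\emptyset$, then $s$ and
$z'$ are the ends of a thread, so $V_s\cap V_{z'}=0$ by flexibility. If
$\sigma\cap\cS_e=\emptyset$, then $w\in V_s\cap V_{z'}$ is not causal.
\end{proof}

\section{Gluing the blocks}\label{gluing}

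Place the copy $gW$ of the block at each vertex $gv$. Identify the two
copies of $V_e$ along each edge, using $t_0$. Declare that, for each edge
$e$, the spans of the blocks on its two sides are orthogonal modulo
$V_e$. The result is a Lorentz space $V_\infty$. It is the orthogonal sum
of $W$ and one positive definite space for each other vertex, namely the
complement of $V_e$ in that block, where $e$ points towards $v$. The
group $G$ acts on $V_\infty$, and by Lemma \ref{match} this is a framed
representation. We transport the notation of Section \ref{block} to all
vertices.

\begin{thm}\label{combination}
The framed representation $V_\infty$ is good.
\end{thm}

The proof uses the following estimate, in which
$\HH_\emptyset=\emptyset$.

\begin{lemma}\label{step}
There is $K$ such that the following hold for $\sigma\in\cU$, an edge $e$
at $v$, and $x\in\HH_\sigma$.
\begin{enumerate}
\item $\pi_ex$ is within $K$ of
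$\HH_{\sigma\cap\cS_e}\cup\HH_{z(e)}$.
\item If $\sigma\cap\cS_e=\emptyset$ then $d(x,\HH_e)\ge1/K$. Otherwise
$d(x,\HH_{\sigma\cap\cS_e})\le Kd(x,\HH_e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The pairs with $d(\HH_\sigma,\HH_e)\le1$ form finitely many orbits. For
them, apply Lemmas \ref{two} and \ref{geometry}(4). For the other pairs
(2) is clear, and $\pi_e\HH_\sigma$ has universally bounded diameter.
Each $\HH_\sigma$ has a point at uniformly bounded distance from
$\HH(V)$, so (1) follows from Lemma \ref{geometry}(2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{combination}]
We verify condition (b) of Lemma \ref{qi}. Let $x\in\HH_s$ and
$y\in\HH_{s'}$. Let $e_1,\dots,e_n$ be a shortest path from $T_s$ to
$T_{s'}$, with vertices $v_0,\dots,v_n$; possibly $n=0$. Put $x_0=x$,
$x_i=\pi_{e_i}x_{i-1}$ and $x_{n+1}=y$. Vectors $a,b$ on opposite sides
of an edge $e$ satisfy $\la a,b\ra=\la\pr_ea,b\ra$. Hence
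\begin{equation}\label{product}
\cosh d(x_i,x_j)=\prod_{i\le r<j}\cosh d(x_r,x_{r+1})\qquad(i<j).
\end{equation}

{\bf Disjointness.} Suppose $s\ne s'$ and $x=y$. For $n=0$ this
contradicts Lemma \ref{geometry}(3). For $n>0$ we get
$x=x_1\in\HH_{e_1}$, which contradicts Lemma \ref{geometry}(4).

{\bf Quasiconvexity.} For a vertex or edge $\omega$ let
$Y_\omega=\bigcup_{s\in\cS_\omega}\HH_s$. The union over $\cS^0$ is
quasiconvex, and each $\HH_\lambda$ with $\lambda\in\Lambda$ is convex
and comes within a uniform distance of it. So $Y_v$ is quasiconvex.

For $1\le i\le n$, the point $x_i$ is within $\ell K$ of $Y_{e_i}$. To
see this, start from $x_0\in\HH_s$ if $i\le\ell$, and from
$x_{i-\ell}\in\HH_{e_{i-\ell}}$ otherwise. Apply Lemma \ref{step}(1) at
most $\ell$ times, using that projections are 1-Lipschitz. At each step
the current set of strands is intersected with the next $\cS_e$ or
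replaced by a single seam. At the end it is a singleton, by Lemma
\ref{overlap}.

Thus each segment $[x_i,x_{i+1}]$ is uniformly close to $Y_{v_i}$. By
\eqref{product}, the triangle $x,x_i,y$ has a right angle at $x_i$ or is
degenerate, so $x_i$ is within 1 of $[x,y]$. By convexity, $[x,y]$ lies
within 1 of the union of these segments. So $Y$ is quasiconvex.

{\bf Bounding $d_X$.} Suppose $d(x,y)\le R$. By \eqref{product} every
$x_i$ is within $R$ of $x$. Iterating Lemma \ref{step}(2) gives $K'$ with
the following property.
\begin{itemize}
\item[($*$)] Suppose a point is within $r$ of $\HH_e$ for each edge $e$
of a path $\omega$ with at most $\ell+2$ edges. If
$\cS_\omega=\emptyset$ then $r\ge1/K'$. Otherwise the point is within
$K'r$ of $\HH_{\cS_\omega}$.
\end{itemize}
A minimal path with $\cS_\omega=\emptyset$ has at most $\ell+2$ edges.
Indeed, deleting its first or its last edge puts it in the supports of
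two distinct strands. If $e_i,\dots,e_j$ is such a path, then ($*$)
applied to $x_i$ gives $d(x_i,x_j)\ge1/K'$. By \eqref{product}, the
number of edge-disjoint subpaths of this kind is bounded in terms of $R$.

Now cut $e_1,\dots,e_n$ greedily into maximal pieces that each lie in the
support of one strand. By the last paragraph, the number of pieces is
bounded in terms of $R$. If a piece has more than $\ell$ edges, then its
strand passes within $K'R$ of $x$, by ($*$). For each edge $e_i$ of a
shorter piece, some strand of $\cS_{e_i}$ passes within $R+\ell K$ of
$x$. We obtain a sequence of strands from $s$ to $s'$, of bounded length,
all passing at bounded distance from $x$, in which consecutive supports
share a vertex. By Lemmas \ref{geometry}(1), \ref{geometry}(3) and
\ref{two}(1), points at bounded distance in two such consecutive strands
are at bounded distance in $X$. So $d_X(x,y)$ is bounded in terms of $R$.
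\end{proof}

\begin{lemma}\label{flex}
The pairs in $\cP$ are $(\epsilon,\delta)$-flexible in $V_\infty$, where
$\delta=\min(\delta_0/2,\eta^3)$.
\end{lemma}

\begin{proof}
Let $(s,s')\in\cP$, let $u,u'$ be the prescribed vectors, and take
$e_i,v_i$ as above. Put $z_i=z(e_i)$ and $u_i=o_{z_i}$ for
$1\le i\le n$. If $s$ is not a thread, put $z_0=s$ and $u_0=u$. Otherwise
let $z_0$ be an end of $s$ at $v_0$, and $u_0=o_{z_0}$. Define $z_{n+1}$
and $u_{n+1}$ from $s'$ in the same way. Then $z_i=z_{i+1}$ implies
$u_i=u_{i+1}$, except possibly when $n=0$ and exactly one of $s,s'$ is a
thread. In that case use the vector prescribed on the other strand for
both.

We require $\cP^0$ to contain the translates to $v$ of the pairs
$(z_i,z_{i+1})$ with $z_i\ne z_{i+1}$. We require $N$ to be so deep that,
if $s'$ is a thread, it is not equivalent under $N\cap G_{v_n}$ to a
thread through $e_n$ (when $n>0$) or to $s$ (when $n=0$). This is
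possible by Proposition \ref{basic}(6), since $s'\notin\cS_{e_n}$.

In the copy of $V$ at $v_i$, choose $b_i$ with projections $u_i,u_{i+1}$
and $\la b_i,b_i\ra\le-1+O(\eta^3)$. If $z_i=z_{i+1}$, take $b_i=u_i$. We
now add to $b_0,b_1,\dots$ in turn vectors of norm $O(\eta)$ from the
respective copies of $U$. This leaves the projections $u_i$ unchanged.
There are two kinds of correction.

For $i\ge1$ we arrange that $\pr_{e_i}b_i=\pr_{e_i}b_{i-1}$. The
components in $V_{z_i}$ already agree, and the components in
$V_{e_i}\ominus V_{z_i}$ have norm $O(\eta)$. By \eqref{steep}, the
projection of $V_{e_i}\ominus V_{z_i}$ to $U$ shrinks norms by a factor
of at most 2. So its adjoint, the projection
$U\to V_{e_i}\ominus V_{z_i}$, has a right inverse of norm at most 2.
This gives the correction.

If $s'$ is a thread, we finally arrange that $\pr_{s'}b_n=u'$. For
$x\in E_{s'}$, estimate \eqref{small} gives
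$$\la u',x\ra-\la b_n,\iota x\ra=(\kappa-1)x^0+O(\eta^3)\|x\|+
O(\eta)|\nu(x)|=O(\eta)\Delta(x,x)^{1/2}.$$
Extend this functional to $U_0$ by zero on the other orbits of threads.
By \eqref{positive} it is represented by a vector of $U_0$ of norm
$O(\eta)$, which we add to $b_n$. By the choice of $N$, this does not
disturb $\pr_{e_n}b_n$ (or $\pr_sb_0$ when $n=0$). If $s$ is a thread, we
correct $b_0$ in the same way at the start.

Put $b=\sum_{i=0}^nb_i-\sum_{i=1}^n\pr_{e_i}b_i$. Its projection to the
block at $v_i$ is $b_i$, so $\pr_sb=u$ and $\pr_{s'}b=u'$. Since
$\la\pr_{e_i}b_i,\pr_{e_i}b_i\ra\ge\la u_i,u_i\ra=-1$, we have
$$\la b,b\ra=\sum_{i=0}^n\la b_i,b_i\ra-
\sum_{i=1}^n\la\pr_{e_i}b_i,\pr_{e_i}b_i\ra\le-1+O(\eta^2)<-1+\epsilon.
\qedhere$$
\end{proof}

\section{Finite dimension}\label{finite}

For a group $\Gamma$, let $R(\Gamma)$ be the Grothendieck ring of its
finite-dimensional unitary representations, and let $I(\Gamma)$ be the
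ideal of elements of dimension 0. If $P$ is free abelian, then $R(P)$ is
the group ring of the torus of characters, and $I(P)^2$ consists of the
elements of $I(P)$ with trivial determinant. The following is proved in
the Appendix.

\begin{prop}\label{spectra}
Let $P_1,\dots,P_m$ be pairwise nonconjugate maximal abelian subgroups of
a layered limit group $\Gamma$. The image of $R(\Gamma)\to\prod R(P_i)$
contains $\prod I(P_i)^2$.
\end{prop}

We also use that every finite-dimensional unitary representation of a
finitely generated subgroup of a limit group is a summand of the
restriction of such a representation of the whole group. To see this,
pull back by a retraction as in Proposition \ref{basic}(5) and induce.

\begin{prop}\label{close}
Let $\Phi\subset G$ be finite. There is a finite-dimensional, even,
framed representation of $G$ that contains the $A$-module $W$, in which
$t$ extends $t_0$, and in which $\la x,gy\ra$ has the same value as in
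$V_\infty$ for all $x,y\in W$ and $g\in\Phi$.
\end{prop}

\begin{proof}
Write the elements of $\Phi$ as reduced words
$a_0t^{\pm1}a_1\cdots t^{\pm1}a_n$, with $n\le n_0$ and all $a_i$ in a
finite set $\Phi_0\subset A$. Put $C^-=C$ and $C^+=C'$.

{\bf Enlarging.} We build $A$-modules $W_j$, with $C^\pm$-invariant
Lorentz subspaces $W_j^\pm$ and $\varphi$-equivariant isometries
$t_j:W_j^-\to W_j^+$. Start with $W_0=W$ and $W_0^\pm=V_{e^\pm}$. Let
$\tau_j^\pm$ be a copy of $W_j\ominus W_j^\mp$, made into a
$C^\pm$-module by $\varphi$. Embed it in a finite-dimensional orthogonal
$A$-module $U_j^\pm$ so that $a\tau_j^\pm\perp\tau_j^\pm$ for
$a\in\Phi_0\setminus C^\pm$. For this, induce from a finite index
subgroup that retracts to $C^\pm$ and misses $\Phi_0\setminus C^\pm$. Put
$$W_{j+1}=W_j\oplus U_j^+\oplus U_j^-,\qquad
W_{j+1}^\pm=W_j\oplus\tau_j^\pm.$$
Extend $t_j$ by sending $W_j\ominus W_j^-$ to $\tau_j^+$, and $\tau_j^-$
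to $W_j\ominus W_j^+$. Stop at $j=n_0$.

Apply the letters of a reduced word to $y\in W$, starting from the right.
After the $i$-th stable letter $t^{\pm1}$, the vector lies in
$W\oplus\tau_0^\pm\oplus\dots\oplus\tau_{i-1}^\pm$. Indeed, if the next
letters are $ta$, then by reducedness $a$ moves the components in
$\tau_j^\pm$ into $W_{j+1}\ominus W_{j+1}^-$, which $t$ sends to
$\tau_{j+1}^+$. The case of $t^{-1}a$ is symmetric. So the component in
$W$ is computed by replacing $t$ with $t_0\pr_{e^-}$ and $t^{-1}$ with
$t_0^{-1}\pr_{e^+}$. The same rule holds in $V_\infty$. Hence any
extension of $t_{n_0}$ to a representation of $G$ gives the right inner
products. It is also framed, because $t$ extends $t_0$.

{\bf Closing up.} Write $W_{n_0}=V\oplus U'$ and put
$\widehat W=V\oplus U'\oplus U'$. This is an even representation of $A$.
We need the complements of $W_{n_0}^-$ and $W^+_{n_0}$ in $\widehat W$ to
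be isomorphic through $\varphi$. Their difference, as a virtual real
$C$-module, is
$$D=[\widehat W\ominus V_{z(e^-)}]-
\varphi^*[\widehat W\ominus V_{z(e^+)}].$$
If $C=C'$ then $D=0$. Otherwise $D$ has dimension 0, and nontrivial real
characters have even multiplicity in it. So $D$ is the realification of
an integer combination of elements $\chi-1$, where $\chi$ is a unitary
character of $C$. Choose a character $\zeta$ with $\zeta^2=\chi$. Then
$\chi-1$ has the same realification as
$(\zeta-1)^2-(\zeta-1)(\bar\zeta-1)\in I(C)^2$.

By Proposition \ref{spectra} for $A$, there is $\rho_1-\rho_2\in R(A)$
whose restriction to $C$ realifies to $-D$ and whose restriction to $C'$
is zero. After adding a common summand, we may assume that $\rho_2$
extends to $G$, so that $\rho_2|C\cong\varphi^*\rho_2|C'$. Adding the
realification of $\rho_1$ to $\widehat W$ then cancels $D$. Thus
$t_{n_0}$ extends to a $\varphi$-equivariant isometry of $\widehat W$,
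and we have a representation of $G$.

{\bf Evenness.} By adding unitary representations of $G$, we may assume
that $\widehat W\ominus W^+_{n_0}$ contains every real character of $C'$.
We are free to compose $t$ with reflections in the corresponding lines.
If $C=1$ or $C\ne C'$, use this to make $\det t=1$. If $C=C'\ne1$, put
$z=z(e^-)$ and make $\det t=1$ on the isotypic component in
$\widehat W\ominus V_z$ of each real character of $C$. On the other
isotypic components $t$ is complex linear, so again $\det t=1$. Moreover,
each nontrivial real character of $G_z=C\times\la t\ra$ then has even
multiplicity. For threads, evenness follows from the determinant
condition. The stabilizer of every remaining strand is conjugate into
$A$, where we have added only realifications of unitary modules to $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{induction}]
Each strand is a translate of one in $\cS_v$. So for a suitable $\Phi$,
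Proposition \ref{close} reproduces the inner products of $V_\infty$ on
any given finite set of pairs of strands. Use the pairs in $\cP$ and the
pairs from Lemma \ref{stable}. By Theorem \ref{combination} and Lemma
\ref{flex}, the resulting representation is good and has the required
flexibility. The constant $\delta$ does not depend on $k$.
\end{proof}

\begin{proof}[Proof of the Theorem]
The abelian case is Example \ref{frames}, so let $L$ be nonabelian. Let
$P_1,\dots,P_m$ represent the chosen classes. By Proposition
\ref{layered}, $G=L*F$ is layered for some free group $F$. Take
$\cS=G\sqcup\bigsqcup G/P_i$, with the parabolic frames of Example
\ref{frames}. Theorem \ref{induction} gives a good representation
$G\to SO_0(n,1)$. It is discrete and faithful, since the action is proper
and $G$ is torsion-free.

As bridges for $X$, take the edges of a Cayley graph adapted to $L*F$ and
the edges from $g$ to $go_{P_i}$. Let $X'\subset X$ consist of the Cayley
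graph of $L$, the bridges from $L$ to the strands in $L/P_i$, and the
horoball in each of these strands that is centered at the parabolic point
and has the base point on its boundary. There is a 1-Lipschitz retraction
$X\to X'$, so $f$ embeds $X'$ quasi-isometrically. Hence the convex hull
of the limit set of $L$ lies at bounded distance from $f(X')$.

Modulo $L$, the space $X'$ is the union of a compact set and $m$ cusps.
If $P_i$ has rank $r$, any bounded neighborhood in $\HH^n$ of its
horoball has finite volume modulo $P_i$. Indeed, in upper half-space
coordinates this volume is at most a multiple of
$\int_1^\infty h^{n-1-r}h^{-n}\,dh$. So $L$ is geometrically finite, and
it is convex cocompact if $m=0$.

The $P_i$ are parabolic by construction. Conversely, let $g\in L$ be
parabolic. Its fixed point is not a conical limit point. So a ray to this
point stays near $f(X')$ but eventually leaves every neighborhood of an
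$L$-orbit. Points close to two different horoballs are close to that
orbit, so the ray eventually stays near one horoball and ends at its
center. Distinct strands share no point at infinity. Hence $g$ fixes that
strand and is conjugate in $L$ into some $P_i$.
\end{proof}

\begin{prop}\label{dimension}
For each $n$ there is a limit group of cohomological dimension 2 with no
discrete faithful action on $\HH^n$.
\end{prop}

\begin{proof}
List the conjugacy classes of maximal cyclic subgroups of $F_2$. Let
$L_k$ be obtained by extending the first $k$ of these centralizers to
$\Z^2$. It is a limit group of cohomological dimension 2. Suppose every
$L_k$ is discrete in $\mathrm{Isom}(\HH^n)$, and restrict to $F_2$. Each
element of $F_2$ then has translation length 0 for all large $k$. By the
compactness theorems in \cite[Chapters 8 and 10]{kapovich}, a subsequence
converges up to conjugacy to a discrete faithful representation, or after
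rescaling to an action on an $\R$-tree with no global fixed point. In
either case some element has positive translation length in the limit,
which is a contradiction.
\end{proof}

We do not know whether a single $n$ suffices for all hyperbolic limit
groups.

\section{Appendix: Layers and spectra}

The first statement is a form of the standard hierarchy of limit groups
\cite{km,cg}.

\begin{prop}\label{layered}
For each limit group $L$ there is a finitely generated free group $F$
such that $L*F$ is layered.
\end{prop}

\begin{proof}
A maximal abelian subgroup of a free factor remains maximal abelian in
the free product. So free products of layered groups are layered. By
Proposition \ref{basic}(3), it suffices to pass from the finitely
generated subgroups of $\Gamma$ to those of
$\Gamma'=\la\Gamma,t\mid[t,C]=1\ra$.

Let $L<\Gamma'$ be finitely generated. We induct on the number of edge
orbits in an $L$-cocompact subtree of the Bass--Serre tree. If there are
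none, $L$ is conjugate into $\Gamma$. Otherwise, removing the orbit of an
edge $e$ splits $L$ as $A*_DA'$ or $A*_D$, where $D$ is the stabilizer of
$e$ in $L$. The group $D$ is finitely generated, hence so are $A$ and
$A'$, and the induction applies to them.

If $D\ne1$, its centralizer in $\Gamma'$ is a conjugate of
$C\times\la t\ra$, which acts by translations on a line through $e$. A
component of the complement of $Le$ adjacent to $e$ meets this line in a
nonempty proper convex subset. An element of the centralizer that
preserves such a component must therefore fix $e$. So $D$ is maximal
abelian in the groups on both sides. Choose free groups $F,F'$ with $A*F$
and $A'*F'$ layered. Then $(A*_D)*F$ is an extension \eqref{hnn} of
$A*F$, and $(A*_DA')*F*F'*\Z$ is one of $(A*F)*(A'*F')$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{spectra}]
We induct on the number of layers. Let $\Gamma=G$ be as in Section
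\ref{tree}. Enlarging the list of subgroups, we may assume that we are
given an equivariant choice of $x_s\in I(G_s)^2$ for a family of strands
that includes the seams.

{\bf The strands other than threads.} By induction there is
$y\in I(A)$ that restricts to $x_s|A_s$ for all $s\in\cS^0$. In
particular $y|C=\varphi^*y|C'$. Write $y=\rho_1-\rho_2$, where $\rho_2$
extends to $G$. Then $\rho_1|C\cong\varphi^*\rho_1|C'$, so $\rho_1$
extends as well. Thus $y$ is the restriction of some $x\in I(G)$.

If $C=C'\ne1$, we must still correct $x$ on $G_z=C\times\la t\ra$. The
error is a sum of differences of two characters with the same restriction
$\chi$ to $C$. Take a unitary $A$-module containing $\chi$. Let $t$ act
by any unit scalar on a $\chi$-line, and trivially on its complement. The
difference of two such extensions vanishes on $A$ and makes the required
correction.

Now replace $x$ by $x-(\det x-1)$. This does not affect the strands
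already treated, and it makes $x|G_\lambda\in I(G_\lambda)^2$ for every
thread $\lambda$.

{\bf The threads.} Let $\lambda$ be a thread with $G_\lambda=\la g\ra$.
It remains to realize each product $(\chi_1-1)(\chi_2-1)$ on $G_\lambda$
by an element of $R(G)$ that vanishes on the stabilizers of all strands
outside $G\lambda$.

Fix an edge $e$ of $T_\lambda$. By Proposition \ref{basic}(6) there is a
finite index subgroup $H_0>G_\lambda$ such that the only edges of
$T_\lambda$ in $H_0e$ are those in $G_\lambda e$. Start with the basic
subgroup $G_\lambda$ and apply Lemma \ref{free} twice, inside $H_0$.
First, if $C\ne1$, add a finite index subgroup of $G_{z(e)}$. The threads
through $e$ now lie in finitely many orbits of the group obtained. Add a
factor for each of these orbits other than that of $\lambda$. Call the
result $J$, and let $H<H_0$ be a finite index subgroup that retracts to
$J$.

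Let $\phi_1:H\to J\to\Z$ send $g$ to 1 and kill the other factors. Let
$\phi_2:H\to\Z$ count, with sign, the edges of $He$ on the path from $v$
to $hv$. We orient $e$ so that $\phi_2(g)=1$. Let $s$ be a strand outside
$H\lambda$. If $T_s$ has no edge in $He$, then $\phi_2$ kills
$H\cap G_s$. If it has such an edge, then $\phi_1$ kills a finite index
subgroup of $H\cap G_s$, and hence all of it.

Regard $\chi_1,\chi_2$ as characters of $\Z$, and consider
$$\Ind_H^G\big((\chi_1\circ\phi_1-1)(\chi_2\circ\phi_2-1)\big).$$
By Mackey's formula, its restriction to $G_s$ is a sum over the
$H$-orbits in $Gs$. The orbit $H\lambda$ contributes
$(\chi_1-1)(\chi_2-1)$. On every other orbit one of the two factors
vanishes.
\end{proof}

\end{document}
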